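\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{parskip}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\renewcommand{\epsilon}{\varepsilon}

\title{\textbf{Growth of Danzer sets in the plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}

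\begin{document}
\maketitle

\begin{abstract}
A Danzer set is a subset of the plane which meets every convex set of area one. Bambah and Woods constructed one with $O(T^2\log T)$ points in the disc of radius $T$, and random constructions give the same bound. We prove that there is a Danzer set with $O(T^2(\log T)^{0.823})$ points in this disc. The proof uses two interlocking recursions, which we call \textit{forcing} and \textit{weak forcing}, for short vectors in commensurable lattices in $\R^3$.
\end{abstract}

\section{Statement of the problem and main results}

A set $Y\subseteq\R^2$ is called a \textit{Danzer set} if it meets every convex set of area $1$. We measure its size by the growth of $\#(Y\cap B(0,T))$, which is necessarily at least of order $T^2$. In the 1960s Danzer asked whether this order can be attained, and more generally one wants to know how slowly a Danzer set can grow. The history of the problem is surveyed in~\cite{Adiceam}.

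The natural candidates with quadratic growth fail. Bambah and Woods~\cite{BW} showed that a finite union of translated lattices is never a Danzer set, and Solomon and Weiss~\cite{SW} proved the same for cut-and-project sets. Solan, Solomon and Weiss~\cite{SSW} showed that a Danzer set cannot have boundedly many points in all convex sets of area $1$. On the other hand, quadratic growth is possible if one only has to meet axis-parallel rectangles~\cite{SS}.

The best published upper bound known to us is $O(T^2\log T)$, obtained in~\cite{BW} by using one lattice for each dyadic aspect ratio. The $\epsilon$-net theorem of Haussler and Welzl~\cite{HW} leads to the same bound~\cite{SW}. Independent random points cannot do better, since $n$ of them in a square leave an empty convex set with area of order $(\log n)/n$; see~\cite{PY} for sharp results. This raises the question of whether the factor $\log T$ is necessary. We show that a power of it can be saved.

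Let $\gamma_0=0.8229\ldots$ be the unique positive solution of
\[(3^{\gamma}-2)(4^{\gamma}-1)=1.\]

\begin{theorem}\label{main}
For every $\gamma>\gamma_0$, and in particular for $\gamma=0.823$, there is a Danzer set $Y\subseteq\R^2$ such that
\[\#(Y\cap B(0,T))=O\bigl(T^2(\log T)^{\gamma}\bigr)\qquad (T\geq 2).\]
\end{theorem}

The finite form of the question, known as the Danzer--Rogers problem, asks how many points are needed to meet all convex subsets of a square with a given area. Here too we improve on the bound $O(\epsilon^{-1}\log\epsilon^{-1})$ from the $\epsilon$-net theorem.

\begin{theorem}\label{nets}
For every $\gamma>\gamma_0$ and $0<\epsilon<1/2$, there is a set of $O_\gamma\bigl(\epsilon^{-1}(\log\epsilon^{-1})^{\gamma}\bigr)$ points in $[0,1]^2$ which meets every convex subset of $[0,1]^2$ of area at least $\epsilon$.
\end{theorem}

Section~\ref{sec:2} translates both theorems into a question about lattices in $\R^3$. Section~\ref{sec:3} develops the two recursions, which are responsible for the exponent $\gamma_0$. The point set is constructed in Section~\ref{sec:4}.

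\begin{remark}
We do not decide whether there is a Danzer set with growth $O(T^2)$, and we do not claim that $\gamma_0$ is optimal. Our argument is restricted to the plane, so it does not improve the bound $O(T^d\log T)$ of~\cite{SW} in $\R^d$ for $d\geq3$.
\end{remark}

\section{Lattice interpretation of Theorem \ref{main}}\label{sec:2}

Throughout, we may assume that $\gamma_0<\gamma\leq1$. The notation $A\lesssim B$ means $A\leq CB$ with $C$ depending at most on $\gamma$, and $|\cdot|_\infty$ denotes the supremum norm.

\subsection{Reduction to parallelograms}

The passage from squares to the whole plane is due to Solomon and Weiss~\cite{SW}. We include a short argument.

\begin{lemma}\label{gluing}
Theorem~\ref{nets} implies Theorem~\ref{main}.
\end{lemma}
\begin{proof}
For each integer $k\geq0$, rescaling Theorem~\ref{nets} gives a set of $\lesssim 4^k(k+1)^\gamma$ points meeting every convex subset of $[-2^k,2^k]^2$ of area at least $1/16$. Let $Y_k$ consist of those of its points with supremum norm at least $2^{k-2}$, and let $Y=\bigcup_kY_k$. Only the sets with $2^k\leq4T$ meet $B(0,T)$, so $Y$ has the required growth.

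Let $K$ be convex of area $1$. It is bounded, and we may assume that it is open. Choose a point $z$ of its closure for which $M=|z|_\infty$ is maximal. Then $M\geq1/2$, so $2^{k-1}\leq M\leq 2^k$ for some $k\geq0$. The convex set $z+\frac14(K-z)\subseteq K$ has area $1/16$, and its points have supremum norm between $M/2$ and $M$. It therefore meets $Y_k$.
\end{proof}

Let $n$ be a large power of $2$. By a \textit{tube} we mean a parallelogram
\[P=\{(x,y): |x-x_0|\leq L,\ |y-y_0-s(x-x_0)|\leq w\}\subseteq[0,1]^2,\]
where $L$ and $w$ are integer powers of $2$ with $Lw=1/n$. The inclusion in the square implies that $L$, $w$ and $|s|L$ are at most $1$. In particular $w\in\{1,\frac12,\dots,\frac1n\}$.

\begin{lemma}\label{tubes}
Every convex set $K\subseteq[0,1]^2$ of area at least $101/n$ contains a tube.
\end{lemma}
\begin{proof}
By John's theorem, $K$ contains an open ellipse with at least a quarter of its area. This ellipse is the image of the open unit disc under a map
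\[(\sigma,\tau)\mapsto(x_0+2L'\sigma,\ y_0+2sL'\sigma+2w'\tau),\qquad L',w'>0.\]
Comparing areas gives $4\pi L'w'\geq101/(4n)$, so $L'w'\geq2/n$. The image of $[-\frac12,\frac12]^2$ is a parallelogram in $K$ with parameters $L'$ and $w'$. Take $L$ to be the power of $2$ in $(L'/2,L']$ and put $w=1/(nL)\leq w'$.
\end{proof}

Since $\gamma>\gamma_0$ is arbitrary, it now suffices to prove the following.

\begin{theorem}\label{mainv2}
If $n$ is a sufficiently large power of $2$, then some set of $\lesssim n(\log n)^\gamma(\log\log n)^2$ points meets every tube.
\end{theorem}

\subsection{Tubes as norms on $\R^3$}

For $\vv=(v_1,v_2,v_3)$ with $v_3>0$, write $\pi(\vv)=(v_1/v_3,v_2/v_3)$. Put $Q=n^{1/3}$. To a tube $P$ we attach the linear forms
\[X=\frac{v_1-x_0v_3}{QL},\qquad Y=\frac{v_2-y_0v_3-s(v_1-x_0v_3)}{Qw},\qquad Z=\frac{v_3}{Q},\]
and the norm $\|\vv\|_P=\max(|X|,|Y|,|Z|)$. These forms have determinant $1/(Q^3Lw)=1$. When $Z>0$, the point $(x,y)=\pi(\vv)$ satisfies
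\begin{equation}\label{position}
x-x_0=L\,\frac XZ,\qquad y-y_0-s(x-x_0)=w\,\frac YZ .
\end{equation}
Thus $\pi(\vv)\in P$ if and only if $|X|,|Y|\leq Z$. Solving for the coordinates of $\vv$ also gives
\begin{equation}\label{compare}
|\vv|_\infty\leq3Q\,\|\vv\|_P\qquad(\vv\in\R^3).
\end{equation}

For a unimodular lattice $\Lambda\subseteq\R^3$ and $R>0$, define
\[F(\Lambda,R)=\{\pi(\vv):\vv\in\Lambda,\ 0<v_3\leq RQ\}.\]
This set does not depend on any tube. Siegel's mean value theorem~\cite{Siegel} states that, if $\Lambda$ is distributed according to the $\SL_3(\R)$-invariant probability measure on unimodular lattices, then the expected number of nonzero points of $\Lambda$ in a Borel set equals the volume of that set. Applying this to a pyramid, we get
\begin{equation}\label{siegel}
\mathbb E\,\#\bigl(F(\Lambda,R)\cap\Omega\bigr)\leq R^3n/3
\end{equation}
for every translate $\Omega$ of the unit square.

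\section{Short vectors in commensurable lattices}\label{sec:3}

In this section we work with an arbitrary norm $\|\cdot\|$ on $\R^3$.

\subsection{Heights of rational lines}

Let $\DD$ be the group of $3\times3$ diagonal matrices with positive rational diagonal entries, and let $I$ be its identity. A \textit{line} will mean a one-dimensional subspace of $\Q^3$. The \textit{height} of a line $\ell$ at $d\in\DD$ is
\[h_\ell(d)=\log\min\bigl\{\|\vv\|:\vv\in\ell\cap d\Z^3,\ \vv\neq0\bigr\}-\tfrac13\log\det d .\]
For a positive integer $m$, write
\[z_m=\diag(1/m,1,1),\qquad \Delta_m=\tfrac13\log m .\]
Since $d\Z^3\subseteq z_md\Z^3$, we always have
\begin{equation}\label{shift}
h_\ell(z_md)\leq h_\ell(d)+\Delta_m .
\end{equation}

When the index is prime, the height can change in only two ways. Given a prime $p$, we use the notation
\[u=\tfrac13\log p,\qquad a=\diag(p,1,1),\qquad a'=\diag(1,p,1),\qquad b=aa'.\]

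\begin{lemma}\label{increments}
Let $\ell$ be a line and $d\in\DD$.
\begin{enumerate}
\item[\textup{(i)}] The differences $h_\ell(ad)-h_\ell(d)$ and $h_\ell(a'd)-h_\ell(d)$ belong to $\{-u,2u\}$. They do not change when $d$ is replaced by $z_md$ with $p\nmid m$.
\item[\textup{(ii)}] The differences $h_\ell(b^{j+1}d)-h_\ell(b^jd)$ belong to $\{-2u,u\}$ and are non-decreasing in $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\ell=\Q\vv$ and $d=\diag(d_1,d_2,d_3)$. For a prime $q$, let $\nu_q$ be the $q$-adic valuation, with $\nu_q(0)=\infty$. A rational multiple $t\vv$ lies in $d\Z^3$ if and only if $\nu_q(t)\geq\max_i(\nu_q(d_i)-\nu_q(v_i))$ for every $q$. Hence
\[h_\ell(d)=\log\|\vv\|+\sum_q\Bigl(\max_i\bigl(\nu_q(d_i)-\nu_q(v_i)\bigr)-\tfrac13\sum_i\nu_q(d_i)\Bigr)\log q .\]
Multiplication by $a$, $a'$ or $b$ affects only the term $q=p$, whereas multiplication by $z_m$ with $p\nmid m$ does not affect this term. Multiplication by $a$ or $a'$ increases the maximum by $0$ or $1$ and the inner sum by $1$, which proves (i).

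At $b^jd$ the maximum has the form $\max(k+j,k')$, where $k,k'\in\Z\cup\{-\infty\}$ are not both infinite. Its increments are $0$ or $1$ and are non-decreasing, while the inner sum increases by $2$ at each step. This proves (ii).
\end{proof}

\subsection{Forcing and weak forcing}

Fix a parameter $\lambda>0$.

\begin{definition}\label{exceptional}
The norm is \textbf{exceptional} at $d\in\DD$ if the following conditions hold.
\begin{enumerate}
\item[(I)] Some line $\ell$ satisfies $h_\ell(d)\leq-2\lambda$.
\item[(II)] If two lines satisfy $h_\ell(d)\leq-2t-\lambda$ and $h_{\ell'}(d)\leq t-\lambda$ for some $t\geq0$, then $\ell=\ell'$.
\end{enumerate}
It is exceptional on a subset of $\DD$ if it is exceptional at each element of that subset.
\end{definition}

We look for small sets on which being exceptional produces a very short vector. In the second version below, the vector is allowed to appear in a different lattice, provided that it is correspondingly shorter.

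\begin{definition}
Let $D>0$, let $W\subseteq\DD$ be finite, and let $M$ be a set of positive integers smaller than $e^{3D}$.
\begin{itemize}
\item The set $W$ \textbf{forces depth $D$} if, for every $c\in\DD$ and every norm exceptional on $cW$, there is a line $\ell$ with
\[h_\ell(c)\leq-D-\lambda.\]
\item The pair $(W,M)$ \textbf{weakly forces depth $D$} if, for every $c\in\DD$ and every norm exceptional on $cW$, there are a line $\ell$ and $m\in M$ with
\[h_\ell(z_mc)\leq-\tfrac12(D+\Delta_m)-\lambda.\]
\end{itemize}
\end{definition}

\begin{prop}\label{forcing}
There is a constant $D_0=D_0(\gamma)$ with the following property. If $\lambda\geq D_0$, then for every $D\geq3$ some set of at most $D^\gamma$ matrices forces depth $D$.
\end{prop}

\subsection{The two recursions}

In the next three lemmas $p$ is a prime, $W$ forces depth $u=\frac13\log p$, and $(W',M)$ weakly forces depth $u$. Every $m\in M$ is then smaller than $p$, so $p\nmid m$ and $\Delta_m<u$. Put
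\[U=W\cup aW'\cup\{z_m:m\in M\}.\]

\begin{lemma}\label{dichotomy}
If the norm is exceptional on $cU$, then there is a line $\ell$ with $h_\ell(c)\leq-u-\lambda$ which satisfies one of the following:
\begin{enumerate}
\item[\textup{(A)}] $h_\ell(ac)\leq-2u-\lambda$;
\item[\textup{(B)}] $h_\ell(z_mc)\leq-\frac12(5u+\Delta_m)-\lambda$ for some $m\in M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Applying the two hypotheses at $c$ and at $ac$ respectively, we obtain lines $\ell,\ell'$ and $m\in M$ with
\[h_\ell(c)\leq-u-\lambda,\qquad h_{\ell'}(az_mc)\leq-\tfrac12(u+\Delta_m)-\lambda .\]
Let $d=z_mc$ and $t=\frac12(u-\Delta_m)>0$. By \eqref{shift} and Lemma~\ref{increments}(i),
\[h_\ell(d)\leq h_\ell(c)+\Delta_m\leq-2t-\lambda,\qquad h_{\ell'}(d)\leq h_{\ell'}(ad)+u\leq t-\lambda .\]
As $d\in cU$, Condition (II) gives $\ell=\ell'$.

By Lemma~\ref{increments}(i), the differences $h_\ell(ac)-h_\ell(c)$ and $h_\ell(ad)-h_\ell(d)$ have a common value, which is $-u$ or $2u$. The first value gives (A). The second gives
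\[h_\ell(d)=h_\ell(ad)-2u\leq-\tfrac12(u+\Delta_m)-2u-\lambda,\]
which is (B).
\end{proof}

\begin{lemma}\label{four}
The pair $(a^{-1}U,\ \{1\}\cup pM)$ weakly forces depth $D$ for every $D\in[2u,4u]$.
\end{lemma}
\begin{proof}
The elements of $\{1\}\cup pM$ are smaller than $p^2=e^{6u}\leq e^{3D}$. Suppose that the norm is exceptional on $ca^{-1}U$, and apply Lemma~\ref{dichotomy} at $a^{-1}c$. In case (A) we have $h_\ell(c)\leq-2u-\lambda\leq-\frac12D-\lambda$, which is the required inequality for the integer $1$. In case (B) we use $z_ma^{-1}=z_{pm}$ and $\Delta_{pm}=\Delta_m+u$ to get
\[h_\ell(z_{pm}c)\leq-\tfrac12(4u+\Delta_{pm})-\lambda\leq-\tfrac12(D+\Delta_{pm})-\lambda .\qedhere\]
\end{proof}

\begin{lemma}\label{three}
Let
\[U^*=U\cup b^3W\cup\{ab^2\}\cup\{b^3z_m:m\in M\}.\]
Then $b^{-1}U^*$ forces depth $3u$, and hence every smaller depth.
\end{lemma}
\begin{proof}
Suppose that the norm is exceptional on $cU^*$. We have to find a line of height at most $-3u-\lambda$ at $bc$. Let $\ell$ be given by Lemma~\ref{dichotomy}. Since $b^3W\subseteq U^*$, there is also a line $\ell''$ with
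\[h_{\ell''}(b^3c)\leq-u-\lambda .\]
We first show that $\ell=\ell''$.

In case (A), take $d=ab^2c$, so that $a'd=b^3c$. Lemma~\ref{increments} gives
\[h_\ell(d)\leq h_\ell(ac)+2u\leq-\lambda,\qquad h_{\ell''}(d)\leq h_{\ell''}(b^3c)+u\leq-\lambda .\]
In case (B), take $d=b^3z_mc$ and $t=\frac12(u-\Delta_m)>0$. Then \eqref{shift} and Lemma~\ref{increments}(ii) give
\[h_{\ell''}(d)\leq h_{\ell''}(b^3c)+\Delta_m\leq-2t-\lambda,\qquad h_\ell(d)\leq h_\ell(z_mc)+3u\leq t-\lambda .\]
In both cases $d\in cU^*$, and Condition (II) yields $\ell=\ell''$.

Thus $\ell$ has height at most $-u-\lambda$ at both $c$ and $b^3c$. If $h_\ell(bc)-h_\ell(c)=-2u$, we are done. Otherwise, by Lemma~\ref{increments}(ii), all three increments between $c$ and $b^3c$ equal $u$. In that case $h_\ell(bc)=h_\ell(b^3c)-2u\leq-3u-\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{forcing}]
Since $\gamma>\gamma_0$, we can choose $\kappa$ with $(4^\gamma-1)^{-1}<\kappa<3^\gamma-2$. Equivalently,
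\[2+\kappa<3^\gamma,\qquad 1+\kappa<\kappa4^\gamma .\]
Also $\kappa3^\gamma\geq1$, because $4^\gamma-1\leq3^\gamma$ for $\gamma\leq1$. Take $D_0\geq12$ so large that every $D\geq D_0$ satisfies
\begin{align}
(2+\kappa)(D/3+1)^\gamma+2\log D+1&\leq D^\gamma,\label{rec3}\\
(1+\kappa)(D/4+1)^\gamma+\log D&\leq\kappa D^\gamma.\label{rec4}
\end{align}

We prove by induction on $\lceil D\rceil$ that for $D\geq3$ there are a set $W$ forcing depth $D$ and a pair $(W',M)$ weakly forcing depth $D$, with
\[\#W\leq D^\gamma,\qquad\#W'\leq\kappa D^\gamma,\qquad\#M\leq\log D .\]
If $D\leq D_0$, then $D\leq\lambda$, and Condition (I) allows us to take $W=W'=\{I\}$ and $M=\{1\}$.

Now let $D>D_0$. By Bertrand's postulate there is a prime with $D/3\leq u\leq D/3+1$. Since $3\leq u\leq D-1$, the induction hypothesis applies at depth $u$. Lemma~\ref{three} then gives a set forcing depth $D$ with at most $(2+\kappa)u^\gamma+2\log u+1$ elements. By \eqref{rec3}, this number is at most $D^\gamma$.

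Next choose a prime with $D/4\leq u\leq D/4+1$, so that $3\leq u\leq D/3$. The induction hypothesis and Lemma~\ref{four} give a pair weakly forcing depth $D$. Its first member has at most $(1+\kappa)u^\gamma+\log u\leq\kappa D^\gamma$ elements, by \eqref{rec4}. Its second member has at most $1+\log u\leq\log D$ elements.
\end{proof}

\section{Proof of the main result}\label{sec:4}

\subsection{The idea of the construction}

We attach a set of about $n$ points to each matrix $d\in\DD$, in such a way that a tube which avoids these points defines a norm that is exceptional at $d$. The set has two parts.

If the lattice corresponding to $d$ has no short vector, then one of a few sublattices has bounded covering radius after rescaling. Its projection meets the tube, and this accounts for Condition (I).

If the lattice has two independent vectors which violate Condition (II), then some combination of them projects to a point directly above or below the tube. Such points are rare. We can therefore afford to replace each of them by a vertical column of points, and to do this separately for every possible width $w$.

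Now let $d$ run over a set forcing depth $3\log n$. A tube avoiding all our points would give a lattice vector shorter than \eqref{compare} allows. By Proposition~\ref{forcing}, only $\lesssim(\log n)^\gamma$ matrices are needed.

\subsection{A set meeting every tube}

\subsubsection{Preliminaries}

We use two classical facts~\cite[Chapters V and VIII]{Cassels}. Let a lattice in $\R^k$ have covolume $A$ and successive minima $\mu_1\leq\dots\leq\mu_k$ with respect to the supremum norm. Minkowski's second theorem states that
\[A/k!\leq\mu_1\cdots\mu_k\leq A.\]
Moreover, the lattice has a basis whose $j$-th vector has norm at most $\max(1,j/2)\mu_j$.

The following lemma lets us balance a basis by passing to a diagonal sublattice. It plays the role of the dyadic family of lattices in~\cite{BW}. For integers $k_1\geq k_2\geq0$, let $\EE(k_1,k_2)$ be the set of matrices in $\DD$ whose diagonal entries are $2^{k_1},2^{k_2},1$ in some order.

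\begin{lemma}\label{balance}
For every basis $\ff_1,\ff_2,\ff_3$ of $\Z^3$ and all $k_1\geq k_2\geq0$, there is $E\in\EE(k_1,k_2)$ such that the vectors
\[m_1\ff_1+m_2\ff_2,\qquad 0\leq m_1<2^{k_1},\quad0\leq m_2<2^{k_2},\]
represent all cosets of $E\Z^3$ in $\Z^3$.
\end{lemma}
\begin{proof}
The vectors $\ff_1,\ff_2$ are independent modulo $2$. Choose $i$ such that the $i$-th coordinate of $\ff_1$ is odd, and then $j\neq i$ such that the minor of $(\ff_1,\ff_2)$ in the coordinates $i,j$ is odd. Let $E$ have $2^{k_1}$ in position $i$ and $2^{k_2}$ in position $j$.

Suppose that $m_1\ff_1+m_2\ff_2\in E\Z^3$, with $|m_1|<2^{k_1}$ and $|m_2|<2^{k_2}$. Its $i$-th and $j$-th coordinates vanish modulo $2^{k_2}$. Since the minor is odd, $2^{k_2}$ divides $m_2$, and so $m_2=0$. The $i$-th coordinate now shows that $m_1=0$. Hence the listed vectors lie in distinct cosets, and their number equals the index.
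\end{proof}

\subsubsection{Choosing the points}

Put $\lambda=\log\log n$ and $\eta=e^{-3\lambda}=(\log n)^{-3}$. For large $n$, Proposition~\ref{forcing} provides a set $W$ which forces depth $3\log n$ and has $\#W\lesssim(\log n)^\gamma$. We may assume that $I\in W$.

For a matrix $g\in\SL_3(\R)$, to be chosen shortly, consider the unimodular lattices
\[\Lambda_d=(\det d)^{-1/3}\,g\,d\,\Z^3\qquad(d\in\DD).\]
If we use this formula to identify $\Lambda_d$ with $\Z^3$, then the sublattice $E\Z^3$ corresponds to $(\det E)^{1/3}\Lambda_{Ed}$.

Let $S$ be the intersection of $[0,1]^2$ with the union of the following sets, where $d$ runs over $W$.
\begin{itemize}
\item Sets of the \textit{first kind}:
\[F(\Lambda_{Ed},18),\]
where $E\in\EE(k_1,k_2)$ and $0\leq k_2\leq k_1\leq9\lambda$.
\item Sets of the \textit{second kind}:
\[F\bigl(\Lambda_{Ed},\,18(2^{-r}\eta)^{1/3}\bigr)+(0,jw),\]
where $E\in\EE(k,0)$, $w\in\{1,\frac12,\dots,\frac1n\}$, and $k,r,j$ are integers with $0\leq k,r\leq7\log_2n$ and $|j|\leq2^r$.
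\end{itemize}

\begin{lemma}\label{generic}
For large $n$, we can choose $g$ so that $\#S\lesssim n(\log n)^\gamma(\log\log n)^2$ and the following hold for every $d\in W$:
\begin{enumerate}
\item[\textup{(a)}] every nonzero $\vv\in\Lambda_d$ has $|\vv|_\infty\geq1/n$;
\item[\textup{(b)}] every nonzero vector $\bxi=(\xi_1,\xi_2,\xi_3)$ of the dual lattice $\Lambda_d^*$ with $|\bxi|_\infty\leq n$ has $|\xi_2|\geq n^{-3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Only finitely many lattices $Ed\Z^3$ occur above, and each is commensurable with $\Z^3$. Their common stabiliser $\Gamma$ in $\SL_3(\Z)$ therefore has finite index. Choose $g\Gamma$ at random according to the invariant probability measure on $\SL_3(\R)/\Gamma$. Each $\Lambda_{Ed}$, and each dual lattice, then has an $\SL_3(\R)$-invariant distribution, so Siegel's theorem applies to it.

Fix $d\in W$. By \eqref{siegel}, the sets of the first kind contribute $\lesssim\lambda^2n$ points in expectation. For fixed $E,r,w$, summing \eqref{siegel} over $j$ shows that the sets of the second kind contribute $\lesssim\eta n$ points. There are $\lesssim(\log n)^3=\eta^{-1}$ choices of $(E,r,w)$. Consequently $\mathbb E\,\#S\lesssim\lambda^2n\,\#W$, and $\#S$ is at most twice its expectation with probability at least $1/2$.

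The regions excluded in (a) and (b) have volumes $8/n^3$ and $8/n$. Hence (a) or (b) fails for some $d\in W$ with probability at most $16\,\#W/n$, which is less than $1/2$ for large $n$.
\end{proof}

Fix such a matrix $g$, and suppose for a contradiction that some tube $P$ is disjoint from $S$. By (a) and \eqref{compare},
\begin{equation}\label{lower}
\|\vv\|_P\geq n^{-2}\qquad\text{for all }d\in W\text{ and }\vv\in\Lambda_d\setminus\{0\}.
\end{equation}
We apply Section~\ref{sec:3} to the norm $\vv\mapsto\|g\vv\|_P$. For this norm, $\exp h_\ell(d)$ is the least value of $\|\cdot\|_P$ on the nonzero vectors of $\Lambda_d$ in the direction $g\ell$. Let $d\in W$. We claim that the norm is exceptional at $d$.

\subsubsection*{Verifying Condition (I)}

Suppose that every nonzero vector of $\Lambda_d$ has $\|\vv\|_P>e^{-2\lambda}$. The lattice is unimodular in the coordinates $X,Y,Z$, so it has a basis $\ff_1,\ff_2,\ff_3$ whose norms $r_i=\|\ff_i\|_P$ satisfy
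\[r_1\leq r_2\leq r_3,\qquad r_1r_2r_3\leq3/2.\]
Put $k_i=\lceil\log_2(r_3/r_i)\rceil$. Since $r_3/r_1\leq\frac32r_1^{-3}\leq\frac32e^{6\lambda}$, we have $0=k_3\leq k_2\leq k_1\leq9\lambda$ for large $n$.

Let $E\in\EE(k_1,k_2)$ be given by Lemma~\ref{balance}. Every point of $\R^3$ differs from a point of the corresponding sublattice of $\Lambda_d$ by a vector $\sum_it_i\ff_i$ with $0\leq t_i\leq2^{k_i}$. Such a vector has norm at most $5r_3$. After rescaling, the covering radius of $\Lambda_{Ed}$ with respect to $\|\cdot\|_P$ is at most
\[5r_3\,2^{-(k_1+k_2)/3}\leq5(r_1r_2r_3)^{1/3}<6 .\]
Hence some $\vv\in\Lambda_{Ed}$ lies within distance $6$ of the point $(X,Y,Z)=(0,0,12)$. It satisfies $|X|,|Y|\leq6\leq Z\leq18$. Thus $\pi(\vv)$ lies both in $P$ and in a set of the first kind, which is impossible. This proves Condition (I).

\subsubsection*{Verifying Condition (II)}

If Condition (II) fails, then $\Lambda_d$ contains two independent vectors, of norms at most $e^{-2t-\lambda}$ and $e^{t-\lambda}$ for some $t\geq0$. Calling the shorter one $\vv$ and the other $\vv'$, we have
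\[\|\vv\|_P\leq\|\vv'\|_P,\qquad\|\vv\|_P\,\|\vv'\|_P^2\leq\eta .\]
In particular $\|\vv\|_P\|\vv'\|_P\leq1$, and \eqref{lower} gives $\|\vv'\|_P\leq n$. Let $V$ be the intersection of $\Lambda_d$ with the plane spanned by $\vv$ and $\vv'$, and let $\pr=(X,Z)\colon\R^3\to\R^2$.

We first check that $\pr$ is injective on this plane. The cross product $\bxi$ of a basis of $V$ is a nonzero vector of $\Lambda_d^*$, and $\vv\times\vv'$ is a nonzero integer multiple of it. By \eqref{compare}, $|\bxi|_\infty\leq18Q^2\leq n$. The images of this basis under $\pr$ have determinant of absolute value
\[A=\frac{|\xi_2|}{Q^2L}\geq n^{-4},\]
where we used Lemma~\ref{generic}(b). So $\pr(V)$ is a lattice of covolume $A$.

Let $\mu_1\leq\mu_2$ be the successive minima of $\pr(V)$ in the supremum norm, and choose a basis $\ff_1,\ff_2$ of $V$ with $|\pr(\ff_i)|_\infty=\mu_i$. Then
\[A/2\leq\mu_1\mu_2\leq A,\qquad\mu_2\leq\|\vv'\|_P .\]
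On $V$ we can write $Y=\alpha X+\beta Z$. Put $\rho=\max(1,|\alpha|,|\beta|)$. In the coordinates $X,Y,Z$, the three $2\times2$ minors of $(\ff_1,\ff_2)$ have absolute values $A$, $|\alpha|A$ and $|\beta|A$. The minors of $(\vv,\vv')$ are obtained from them by multiplication by a nonzero integer. Hence $\rho A\leq2\|\vv\|_P\|\vv'\|_P$, and therefore
\begin{equation}\label{cost}
\rho\,\mu_1\mu_2^2\leq2\|\vv\|_P\|\vv'\|_P^2\leq2\eta .
\end{equation}
We also get $\rho\leq2n^4$ and $\mu_2/\mu_1\leq2\mu_2^2/A\leq2n^6$. Thus the integers
\[k=\lceil\log_2(\mu_2/\mu_1)\rceil,\qquad r=\lceil\log_2(2\rho)\rceil\]
lie between $0$ and $7\log_2n$.

Extend $\ff_1,\ff_2$ to a basis of $\Lambda_d$, and let $E\in\EE(k,0)$ be given by Lemma~\ref{balance}. Rounding coefficients in the basis $\ff_1,\ff_2$ gives a vector of $V$ whose image under $\pr$ is within $\mu_2$ of $(0,6\mu_2)$. Subtracting $m\ff_1$ for a suitable $0\leq m<2^k$, we obtain a vector $\zz\in V\cap2^{k/3}\Lambda_{Ed}$. Since $m\mu_1\leq2\mu_2$, its coordinates satisfy
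\[|X|\leq3\mu_2\leq Z\leq9\mu_2,\qquad|Y|\leq2\rho Z\leq2^rZ .\]
Choose an integer $j$ with $|j|\leq2^r$ and $|Y/Z+j|\leq1$. By \eqref{position},
\[\pi(\zz)+(0,jw)\in P.\]

The vector $2^{-k/3}\zz\in\Lambda_{Ed}$ has the same image under $\pi$ as $\zz$. By \eqref{cost} and $2^r\leq4\rho$, the cube of its $Z$-coordinate is at most
\[2^{-k}(9\mu_2)^3\leq9^3\mu_1\mu_2^2\leq9^3\cdot\frac{2\eta}{\rho}\leq18^3\cdot2^{-r}\eta .\]
So $\pi(\zz)+(0,jw)$ belongs to a set of the second kind. This contradicts $P\cap S=\emptyset$ and proves Condition (II).

\subsubsection*{Completing the proof}

The norm is exceptional on $W$, and $W$ forces depth $3\log n$. Hence some line has $h_\ell(I)\leq-3\log n$, which means that $\Lambda_I$ contains a nonzero vector with $\|\vv\|_P\leq n^{-3}$. This contradicts \eqref{lower}.

Therefore $S$ meets every tube, and Lemma~\ref{generic} gives the bound on $\#S$ in Theorem~\ref{mainv2}. Applying that theorem with a slightly smaller exponent and with $n$ of order $1/\epsilon$, we obtain Theorem~\ref{nets} from Lemma~\ref{tubes}. Theorem~\ref{main} then follows from Lemma~\ref{gluing}. \qed

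\end{document}
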